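# Schottky $r$-matrices for Hitchin's systems: continuation, poles and range

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We continue the dynamical $r$-matrices of Hitchin's systems to all Schottky groups and all values of the dynamical variables, and we find their poles. Every stable, topologically trivial $G$-bundle is shown to have Schottky parameters at which they are regular.*

## Introduction.

Hitchin's systems [Hi] live on the cotangent bundle of the moduli space of $G$-bundles over a compact Riemann surface $X$. When $X$ is uniformized by a Schottky group of rank $l$, each $g\in G^l$ defines a bundle $P_g$. Enriquez [E] wrote the Lax operator and a dynamical $r$-matrix as Poincaré series in these parameters. His theorem concerns classical Schottky groups, with multipliers $q_i$, and assumes
$$\sum_i|q_i|\,(\|{\rm Ad}\,g_i\|+\|{\rm Ad}\,g_i^{-1}\|)<1 .$$
This restricts both the curve and the bundle.

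Other higher genus $r$-matrices are known. Those of Felder [Fe] and Abedin [A] are defined locally, or étale locally, on the moduli space. Those of Dolgushev [Do] and Bertola [Be] concern vector bundles with generic Tyurin data. As for the range of the Schottky parameters, Florentino [Fl] and Casimiro, Ferreira and Florentino [CFF] showed that $g\mapsto P_g$ is a submersion at good unitary points, and asked which bundles are obtained.

Here we remove the hypotheses of [E]. For any Schottky group, the $r$-matrix extends meromorphically to $G^l$. Its polar set is exactly the zero set of a Fredholm determinant $Z$, and off this set the Poisson relations and the dynamical Yang–Baxter equation hold (Theorem 1). We then determine exactly the bundles $P_g$ with $g$ irreducible and $Z(g)\neq0$ (Theorem 2). For every curve of genus at least two, every Schottky uniformization and every connected reductive $G$, they include all stable, topologically trivial bundles. So one formula describes Hitchin's system over the whole stable locus of this topological type. The statement becomes false if "stable" is replaced by "semistable".

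Several of our tools are borrowed. The transfer operator is of Ruelle's type [Ru]. Untwisted Poincaré series are resummed in a similar way in [TW], and $Z$ continues the infinite product of [B] (see [MT] for the untwisted case). Section 4 uses the Iwasawa form of the Wess–Zumino–Witten action [GK], and Section 5 uses the rescaling argument of [CS]. The determinant line, which enters Lemma 8, serves a closely related purpose in Hu's proof of Simpson's closedness conjecture [Hu].

## 1. Schottky groups and twisted forms.

Let $l\ge1$, and let $a$ run over $\pm1,\dots,\pm l$. Let $D_a\subset\mathbf C$ be Jordan domains with disjoint closures and smooth boundaries $\Gamma_a$, oriented counterclockwise. Let $\gamma_a=\gamma_{-a}^{-1}$ be Möbius transformations taking $E_a=\mathbf CP^1-\bar D_a$ onto $D_{-a}$. They generate a free group $\Gamma$, with domain of discontinuity $\Omega$ and fundamental domain $F=\mathbf CP^1-\bigcup D_a$. By Koebe's theorem, every compact Riemann surface of genus $l$ is of the form $X=\Omega/\Gamma$. Put $p_i=\gamma_i^{-1}(\infty)$.

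Let $G$ be a connected complex reductive group, $\mathfrak g$ its Lie algebra and $\mathfrak z$ the centre of $\mathfrak g$. An invariant nondegenerate symmetric form identifies $\mathfrak g^*$ with $\mathfrak g$. It also identifies $x\otimes y$ with the endomorphism $\langle y,\cdot\rangle x$. A point $g\in G^l$ defines a homomorphism $\gamma\mapsto g_\gamma$, and a flat bundle $P_g$ trivialized at $\infty$.

For a $\mathfrak g$-valued one-form, put $\gamma^\star\varphi={\rm Ad}(g_\gamma)^{-1}\gamma^*\varphi$. We call $\varphi$ *twisted* if $\gamma^\star\varphi=\varphi$ for all $\gamma$. A form defined near $F$ extends to a twisted form as soon as $\gamma_a^\star\varphi=\varphi$ near each $\Gamma_a$. Its *periods* are the elements $\frac1{2\pi{\rm i}}\oint_{\Gamma_i}\varphi$, $1\le i\le l$.

The cotangent space at $P_g$ to the moduli of bundles trivialized at $\infty$ consists of the twisted forms whose only poles are simple ones on $\Gamma\infty$. The transpose of the differential of $g\mapsto P_g$ is the period map [E, §2]. By the residue theorem, such a form is holomorphic if its periods vanish.

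Let $\mathcal H$ be the direct sum of the spaces of square integrable holomorphic $\mathfrak g$-valued one-forms on the $E_a$. Set
$$(T_gf)_a=\gamma_a^\star\sum_{a'\ne-a}f_{a'},\qquad \Sigma f=\sum_af_a .$$
Since $D_{-a}$ is relatively compact in $E_{a'}$ for $a'\neq-a$, the operator $T_g$ is of trace class, and $(T_gf)_a$ extends across $\Gamma_a$. We define holomorphic functions on $G^l$ by
$$\det(1-tT_g)=\sum_{j\geq 0}Z_j(g)t^j,\qquad Z(g)=\det(1-T_g).$$

**Lemma 1.** *$Z(g)=0$ if and only if there is a nonzero holomorphic twisted form with zero periods. This does not happen when the $g_i$ lie in a common compact subgroup.*

**Proof.** Let $\kappa$ be a rational form with poles in the interior of $F$. Let $f\in\mathcal H$ extend across the boundaries, and put $\varphi=\kappa+\Sigma f$. The form $e_a=f_a-\gamma_a^\star(\varphi-f_{-a})$ is holomorphic near $\bar E_a$, so $\gamma_a^\star e_{-a}$ is holomorphic near $\bar D_a$. Near $\Gamma_a$ we have $\varphi-\gamma_a^\star\varphi=e_a-\gamma_a^\star e_{-a}$. The sphere has no nonzero holomorphic one-form, so
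$$\varphi\text{ is twisted}\iff(1-T_g)f=(\gamma_a^\star\kappa)_a .\tag1$$
By Cauchy's formula, a form holomorphic near $F$, with zero integrals over all the $\Gamma_a$, is $\Sigma f$ for a unique $f$. Taking $\kappa=0$ gives the first assertion.

For the second, use an invariant Hermitian form on $\mathfrak g$. Write $\varphi=d\phi$ on $F$. Then $\gamma_i^\star\phi=\phi+c_i$ near $\Gamma_i$, with $c_i$ constant. Stokes' formula gives $\int_F(\varphi,\varphi)=\sum_i\oint_{\Gamma_i}(c_i,\varphi)=0$. ∎

*Remark.* Computing the traces of the powers of $T_g$ gives, for small $t$,
$$\det(1-tT_g)=\prod_{\{\gamma\}}\prod_{m\ge1}\det(1-t^{|\gamma|}q_\gamma^m\,{\rm Ad}\,g_\gamma).$$
The product is over primitive conjugacy classes, represented by cyclically reduced words. Here $|\gamma|$ is the word length and $q_\gamma$ the multiplier.

## 2. Dynamical $r$-matrices.

For $z$ near $F$ and $w\in\Omega$, set
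$$r(z,w)=\frac1{Z(g)}\sum_{k\ge0}\ \sum_{j+|\gamma|=k}Z_j(g)\,\frac{{\rm Ad}(g_\gamma)^{-1}\,\gamma'(z)}{\gamma(z)-w}.\tag2$$
Where the Poincaré series of [E] converges absolutely, the double sum is its Cauchy product with $\sum Z_j$. So (2) extends the $r$-matrix of [E].

We allow additional marked points $w_1,\dots,w_m$, distinct and interior to $F-\{\infty\}$. On $T^*G^l\times(\mathfrak g^*)^m$, with coordinates $(g_i,\xi_i,\eta_k)$, the brackets are
$$\{f(g),\langle\xi_i,x\rangle\}=\partial^i_xf,\qquad\{\langle\xi_i,x\rangle,\langle\xi_i,y\rangle\}=-\langle\xi_i,[x,y]\rangle .$$
Here $\partial_x^i$ is the left invariant field on the $i$-th factor. Each $\eta_k$ satisfies the second relation, and all other brackets vanish. Put
$$L(z)=\sum_ir(z,p_i)\xi_i+\sum_kr(z,w_k)\eta_k .$$

**Theorem 1.** *Let $\Gamma$ be any Schottky group.*

*(a) The series in (2) converges for every $g\in G^l$ and $z\notin\Gamma w\cup\Gamma\infty$, and its sum is holomorphic in $g$.*

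*(b) The differential of $g\mapsto P_g$ is bijective exactly where $Z\ne0$. There $L(z)dz$ is the Higgs field with periods $\xi_i$ and residues $\eta_k$. The function $r$ extends holomorphically across no zero of $Z$.*

*(c) On $\{Z\ne0\}$ we have*
$$\{L(z)^{(1)},L(w)^{(2)}\}=[r(z,w),L(w)^{(2)}]-[r(w,z)^{(21)},L(z)^{(1)}],\tag3$$
$$[r^{12},r^{23}]+[r^{13},r^{23}]+[r^{13},r^{21}]+\mathcal D^1r^{23}-\mathcal D^2r^{13}=0.\tag4$$
*Here $r^{jk}=r(z_j,z_k)^{(jk)}$ and $\mathcal D^j=\sum_{i,\alpha}(r(z_j,p_i)e^\alpha)^{(j)}\partial^i_{e_\alpha}$, for dual bases $e^\alpha,e_\alpha$.*

We first prove (a). Let $\kappa_w=dz/(z-w)$, times the identity of $\mathfrak g$. Let $(\kappa^k_w)_a$ be the sum of the $\gamma^\star\kappa_w$ over reduced words of length $k+1$ ending in $\gamma_a$. For $w$ in a compact subset of $\Omega$ and $k$ large, its poles lie in $D_a$, and $T_g\kappa_w^k=\kappa_w^{k+1}$. Hence for small $t$,
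$$\sum_\gamma t^{|\gamma|}\gamma^\star\kappa_w=\sum_{|\gamma|\le k}t^{|\gamma|}\gamma^\star\kappa_w+t^{k+1}\Sigma(1-tT_g)^{-1}\kappa_w^k.\tag5$$
The operator $\det(1-tT_g)(1-tT_g)^{-1}$ is holomorphic on $\mathbf C\times G^l$. So (5), multiplied by $\det(1-tT_g)$, is entire in $t$. Its Taylor series, evaluated at $t=1$, is the series in (2). This proves (a), and shows that $r(z,w)dz$ is the right side of (5) at $t=1$.

**Lemma 2.** *Let $Z(g)\ne0$. The form $r(z,w)dz$ is twisted. Its periods are $0$ for $w$ interior to $F$, and its $j$-th period is $\delta_{ij}$ for $w$ interior to $\gamma_i^{-1}F$. Moreover $r(z,\infty)=0$, and*
$$r(z,\gamma_iw)=(r(z,w)-r(z,p_i))\,{\rm Ad}(g_i)^{-1}.\tag6$$

**Proof.** For $w$ interior to $F$, take $k=0$ in (5) and apply (1). The form is twisted for these $w$, hence for all $w$ by continuation.

Its poles and periods are those of the finite sum in (5). The term $\gamma^\star\kappa_w$ contributes to the $j$-th period only if $\Gamma_j$ separates $\gamma^{-1}w$ from $\gamma^{-1}\infty$. This never happens for $w\in F$. For $w\in\gamma_i^{-1}F$ it happens only if $\gamma=e$ and $j=i$.

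For $w$ interior to $\gamma_i^{-1}F$, both sides of (6) have zero periods. Their only finite pole in $F$ is $\gamma_iw$, with residue $1$. They agree by Lemma 1. Finally, $\kappa_\infty=0$. ∎

**Proof of (b) and (c).** Fix a generic $w$ interior to $F$, and $y\in\mathfrak g$. Put $Y(z)={}^tr(w,z)y$ and $x_i=Y(p_i)$. Then $Y(\infty)=0$, the polar part of $Y$ at $w$ is $y/(w-z)$, and $\gamma_i^\star Y=Y-x_i$.

Suppose that $\varphi$ is holomorphic near $F$, except for at most a simple pole at $\infty$, and that $\gamma_j^\star\varphi=\varphi+\epsilon_j$ near $\Gamma_j$. Integrating $\langle Y,\varphi\rangle$ over $\partial F$ gives
$$\langle y,\varphi(w)\rangle=\sum_j\frac1{2\pi{\rm i}}\oint_{\Gamma_j}\big(\langle x_j,\varphi\rangle-\langle Y-x_j,\epsilon_j\rangle\big).\tag7$$

The first two assertions of (b) follow from Lemmas 1 and 2. If $r$ extended across a zero of $Z$, then (7) would hold there by continuity. Every holomorphic twisted form with zero periods would then vanish, contrary to Lemma 1.

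Let $\delta=\{\,\cdot\,,\langle L(w),y\rangle\}$. Relation (3), contracted with $y$, says that
$$E(z)=\delta L(z)+[Y(z),L(z)]-r(z,w)[L(w),y]$$
vanishes. We have $\langle L(w),y\rangle=\sum\langle\xi_i,x_i\rangle+\sum\langle\eta_k,Y(w_k)\rangle$, so
$$\delta g_i=g_ix_i,\qquad\delta\eta_k=-[Y(w_k),\eta_k].$$
The first relation gives $\gamma_i^\star\delta L=\delta L+[x_i,L]$, so $E\,dz$ is twisted. The second shows that $E$ is regular at $w_k$. The poles at $w$ cancel, and the pole of $E\,dz$ at $\infty$ is at most simple.

It remains to find the periods. Apply (7) to $\varphi=\partial^i_xL$, which has zero periods and $\epsilon_j=\delta_{ij}[x,L]$. We get
$$\partial_x^i\langle L(w),y\rangle=\Big\langle x,\frac1{2\pi{\rm i}}\oint_{\Gamma_i}[Y,L]-[x_i,\xi_i]\Big\rangle .$$
On the other hand, $\delta\langle\xi_i,x\rangle=-\langle x,[x_i,\xi_i]\rangle-\partial_x^i\langle L(w),y\rangle$. So $\delta\xi_i=-\frac1{2\pi{\rm i}}\oint_{\Gamma_i}[Y,L]$, and $E\,dz$ has zero periods. By Lemma 1, $E=0$.

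This proves (3). For $m=1$ and $w_1=z_3$, the part of (3) linear in $\eta_1$ is (4). ∎

*Remark.* Up to relabelling and the signs of two terms, (4) is the equation inferred in [E] from the Jacobi identity.

## 3. The range of the parametrization.

A representation is *irreducible* if its image lies in no proper parabolic subgroup. It is *good* if, in addition, its centralizer is the centre of $G$.

**Theorem 2.** *Let $l\ge2$, and let $P$ be a holomorphic $G$-bundle on $X=\Omega/\Gamma$. The following are equivalent.*

*(a) $P\cong P_g$ for an irreducible $g$ with $Z(g)\ne0$.*

*(b) $P$ is topologically trivial, $H^0(X,\mathfrak g_P)=\mathfrak z$, and $P$ has an irreducible holomorphic connection.*

*In particular, (a) holds for every stable, topologically trivial bundle.*

Stable, topologically trivial bundles satisfy (b) by Ramanathan's theorem [Ra]. Conjugating $g$ changes the trivialization at $\infty$ arbitrarily. So Theorem 1 applies near every point of Hitchin's phase space lying over such a bundle.

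Assume (a). Then $P$ is topologically trivial, since $G^l$ is connected. If $\sigma\in H^0(X,\mathfrak g_P)$, then $d\sigma$ is a twisted form with zero periods. By Lemma 1, $\sigma$ is constant, and by irreducibility it lies in $\mathfrak z$. This gives (b).

For the converse, lift $P$ to a topologically trivial bundle for a finite cover of $G$ which is the product of a torus and a simply connected group. The torus factor has Schottky parameters: add holomorphic differentials to a connection so as to kill its monodromy along the $\Gamma_i$. By Lemma 1 it contributes a nonzero constant factor to $Z$. So from now on $G$ is semisimple and simply connected. We embed it in $SL_n$ so that $G\cap SU_n$ is maximal compact, and put $N=(l-1)\dim G$.

Let $M_B={\rm Hom}(\pi_1X,G)/\!/G$, and let $S=G^l/\!/G\subset M_B$, which has dimension $N$. Both are smooth at good points, and good points are dense in $S$. We shall find a *transverse* intersection of $S$ with the space of connections on $P$, by following both to infinity. We use four known facts.

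**(A)** ([S1], [S2]) Semistable $G$-bundles with $\lambda$-connection have a quasi-projective moduli space $\mathcal M$, flat over $\mathbf C$, with fibres $M_\lambda$ of pure dimension $2N$. The group $\mathbf C^\times$ acts by rescaling, and its orbits have limits at $0$. The fibre $M_0$ is the Higgs moduli space. For $\lambda\ne0$, monodromy identifies $M_\lambda$ analytically with $M_B$. The map from $M_1$ to the corresponding space for $SL_n$ has finite fibres. A power $\mathcal L^k$ of $\mathcal L=\det R\Gamma^{-1}$ descends to a very ample bundle on the moduli space for $SL_n$.

We give $\mathcal L^k$ a Fubini–Study metric, and denote by $\omega\ge0$ its curvature form on $\mathcal M$.

**(B)** ([Hi], [Fa], [DP]) The Hitchin map $h:M_0\to B\cong\mathbf C^N$ is proper, with fibres of dimension $N$. Outside a hypersurface $\Delta_0$, it is a smooth Lagrangian fibration in connected tori, whose points are stable with only central automorphisms. Near these tori, $\mathcal M\to\mathbf C$ is smooth and the points with $\lambda\neq0$ are good.

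**(C)** ([S1], [S2, §§3–4]) A solution $(A,\varphi)$ of Hitchin's equations defines the $\lambda$-connection $(\bar\partial_A+\lambda\varphi^*,\lambda\partial_A+\varphi)$. This gives a homeomorphism $M_0\times\mathbf C\to\mathcal M$. On the good locus it is the twistor family of a hyperkähler metric. Solutions with bounded $h(\varphi)$ form a $C^\infty$-precompact set modulo unitary gauge transformations.

We extend $h$ through this homeomorphism to $b:\mathcal M\to B$, and fix a Hermitian norm on $B$.

**(D)** ([Q], [BGS]) Consider operators $\bar\partial+\alpha$, with $\alpha$ traceless, on the trivial Hermitian bundle. The Quillen metric on $\mathcal L$ has potential $c_0\int_X|\alpha|^2$, with $c_0>0$. Under a traceless infinitesimal complex gauge transformation $\zeta$, the logarithm of the Quillen norm varies by a constant times ${\rm Re}\int_X{\rm i}\,{\rm tr}(\zeta\Theta)$, where $\Theta$ is the Chern curvature.

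From now on $\lambda>0$ is small, $R=1/\lambda$, and $S_\lambda$ is $S$ viewed in $M_\lambda$. Constants $c,C>0$ do not depend on $\lambda$. By (C), the points of $M_\lambda$ are represented by flat connections
$$\nabla=d_A+R\varphi+\lambda\varphi^*.\tag8$$

A *chart* near a regular fibre of $h$ is a local biholomorphism $(u,y,\lambda)\mapsto\mathcal M$ over $\mathbf C$ such that, for $\lambda=0$, we have $u=h$ and $y$ is a linear coordinate on the universal cover of the fibre. The variable $y$ may range over an arbitrarily large ball, because deformations of a Stein manifold are trivial on relatively compact subsets. The main step is the following.

**Proposition.** *Let $\Delta\supset\Delta_0$ be an algebraic hypersurface of $B$. There are $b_*\notin\Delta$, a chart, and a sequence $\lambda\to0$, such that $S_\lambda$ contains a holomorphic graph $u=u_\lambda(y)$ with $u_\lambda\to b_*$ uniformly. These graphs lie over an open ball containing a closed fundamental domain of $h^{-1}(b_*)$.*

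## 4. Growth of the Schottky locus.

Put $\tau(g)=\max_i\log\|g_i^{\pm1}\|$.

**Lemma 3.** *There is a continuous function $\Psi$ on $S_\lambda$, with $dd^c\Psi=\omega$ at good points, such that for semisimple $g$*
$$-CR\le\Psi(g)\le CR(1+\tau(g))\ \text{ if }|b|\le1,\qquad\Psi(g)\ge cR^2\ \text{ if }|b|=1.$$

**Proof.** Let $\mathsf H$ be the handlebody with boundary $X$ in which the $\Gamma_i$ bound discs, so that $\pi_1\mathsf H=\Gamma$. Split a flat $\mathfrak{sl}_n$-connection form on $\mathsf H$ as $\mathcal A=\mathcal A_0+\psi$, with $\mathcal A_0$ anti-Hermitian and $\psi$ Hermitian. On $X$, put $\alpha=\mathcal A^{0,1}$ and $\theta=\psi^{1,0}$, and write $|\theta|^2={\rm i\,tr}(\theta\theta^*)$, $|\alpha|^2={\rm i\,tr}(\alpha^*\alpha)$.

Flatness means $d\mathcal A_0+\mathcal A_0^2+\psi^2=0$ and $d\psi+\mathcal A_0\psi+\psi\mathcal A_0=0$. It gives
$${\rm Re}\,\tfrac{\rm i}3{\rm tr}\,\mathcal A^3=\tfrac{4\rm i}3{\rm tr}\,\psi^3-{\rm i}\,d\,{\rm tr}(\psi\mathcal A_0).\tag9$$
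On $X$ we also have ${\rm Re\,i\,tr}(\mathcal A^{1,0}\mathcal A^{0,1})=2|\theta|^2-|\alpha|^2+{\rm i\,tr}(\psi\mathcal A_0)$. Hence
$$I=2\int_X|\theta|^2+\tfrac{4\rm i}3\int_{\mathsf H}{\rm tr}\,\psi^3$$
differs from $\int_X|\alpha|^2$ by the real part of a holomorphic function of $\mathcal A$. By (D), the metric $\|\cdot\|_0^2=e^{c_0I}\|\cdot\|_Q^2$ is flat along holomorphic families.

This metric is gauge invariant. Indeed, for a nonzero vector $\sigma$ of the determinant line, $f(s)=\log\|s\sigma\|_0$ is pluriharmonic on the connected group $C^\infty(\mathsf H,SL_n)$, and left invariant under unitary gauge transformations. For anti-Hermitian $\zeta$, the function $s\mapsto\partial f(\zeta s)$ is holomorphic and purely imaginary, hence constant. So $\partial f$ is closed and right invariant, that is, a character of $C^\infty(\mathsf H,\mathfrak{sl}_n)$. This Lie algebra is perfect, so $f$ is constant.

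We may therefore set $\Psi=\log(\|\sigma\|_0^{2k}/\|\sigma^k\|^2_{FS})$. Compute it with the metric of (8), extended over $\mathsf H$. By the compactness in (C), for $|b|\le1$,
$$\Psi=kc_0I+O(1),\qquad\theta=\tfrac12(R+\lambda)\varphi .$$

To estimate $I$, let $\mathcal F$ be a local flat full flag. In an adapted unitary frame $\mathcal A$ is upper triangular, so ${\rm tr}\,\mathcal A^3=0$ and the diagonal of $\mathcal A$ is closed. Then (9) gives
$$\tfrac{4\rm i}3{\rm tr}\,\psi^3=d\mu_{\mathcal F},\qquad\mu_{\mathcal F}=2{\rm i}\sum_{j<j'}\psi_{j'j}\wedge\psi_{jj'} .$$

Suppose that two flat flags differ in one step. Then $\mu_{\mathcal F}-\mu_{\mathcal F'}$ depends only on the metric, up to scale, of a subquotient of rank two. It is therefore pulled back from hyperbolic three-space. There it is a fixed multiple of the difference of the horospherical area forms centred at two ideal points. In cylindrical coordinates $(\varrho,\vartheta,t)$ about the geodesic joining them, these forms are $(\sinh^2\!\varrho\,dt\pm\tanh\varrho\,d\varrho)\wedge d\vartheta$. Their difference is the differential of $2\log\cosh\varrho\,d\vartheta$, which is smooth and bounded.

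Any two flags are joined by at most $n(n-1)/2$ such steps. So $\mu_{\mathcal F}-\mu_{\mathcal F'}$ always has a primitive of norm at most $C|\psi|$. Cut $\mathsf H$ along the $l$ discs, and apply Stokes' formula to the resulting ball and then to the discs. For any flag $\mathcal F$ constant on $F$, we find
$$I=\int_F\Big(2\sum_j|\theta_{jj}|^2+4\sum_{j<j'}|\theta_{j'j}|^2\Big)+O(R).\tag{10}$$

In particular $\Psi\ge-CR$. Let $\varphi_-$ be the lower triangular part of $\varphi$, diagonal included. Since $\varphi-\varphi_-$ is nilpotent, $|{\rm tr}\,\varphi^j|\le C|\varphi_-|$ for $1\le j\le n$. If $|b|=1$, these traces do not all vanish, so $\int_F|\varphi_-|^2\ge c$ by compactness. Hence $\Psi\ge cR^2$.

For the upper bound, work in the flat trivialization given by $g$, and denote the metric at $z$ by $|\cdot|_z$. Let $m_j$ be the maximum of $\log|e|_z$ over $z\in F$ and unit vectors $e\in\Lambda^j\mathbf C^n$, attained at $(z_j,e_j)$. A generic flag has unit Plücker vectors $w_j$ with all $(w_j,e_j)\ne0$. By compactness we can arrange $|(w_j,e_j)|\ge c$.

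Then $\phi_j=\log|w_j|_z-m_j$ is at least $-C$ at $z_j$. By equivariance it is at most $C\tau$ on a fixed connected neighbourhood of $F$. The Chern connection $\nabla-2\theta=d_A+\lambda(\varphi^*-\varphi)$ has bounded curvature, so
$$\partial\phi_j=-\sum_{i\le j}\theta_{ii},\qquad{\rm i}\,\partial\bar\partial\phi_j=2\sum_{i\le j<i'}|\theta_{i'i}|^2+O(1).$$
The standard estimates for subharmonic functions now bound the mass of the Laplacian of $\phi_j$ on $F$, and the $L^1$ norm of its gradient, by $C(1+\tau)$. Since $|\theta|\le CR$, formula (10) gives $I\le CR(1+\tau)$. ∎

Cover the good part of $S$ by finitely many principal open sets $\{q_\nu\ne0\}$ of $M_B$, consisting of good points and each meeting $S$. Choose them so that there are regular maps $x_\nu,f_\nu:M_B\to\mathbf C^N$, with $f_\nu|_S=0$ and $(x_\nu,f_\nu)$ étale on $\{q_\nu\ne0\}$. Put
$$S_\lambda(a)=S_\lambda\cap\{|b|\le2,\ \max_\nu|q_\nu|\ge e^{-aR}\}.$$
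By (8), when $|b|\le3$ the monodromy in a unitary frame has norm at most $e^{CR}$. So every regular function on $M_B$ has a bound of this form there.

**Lemma 4.** *For some $a$, we have $\int_{S_\lambda(a)\cap\{|b|\le1\}}\omega^N\ge cR^N$.*

**Proof.** Choose a finite surjection $x:S\to\mathbf C^N$, and a nonconstant polynomial $q(x)$ divisible on $S$ by one of the $q_\nu$. Put $\ell=\log(1+|x|^2)$. The least norm of a representative of a point of $S$ is semialgebraic, locally bounded, and attained on the closed orbit. So each point has a semisimple representative with $\tau\le C(1+\ell)$.

Let $V=\delta(R^2+\ell^2+R\log|q|)$, with $\delta$ so small that $V<\Psi$ on $\{|b|=1\}$. Since $\Psi\ge-CR$, the set $O=\{|b|<1,\ \Psi<V\}$ lies in some $S_\lambda(a)$. It is relatively compact in the good locus, and $\Psi=V$ on its boundary. The comparison principle [BT] gives
$$\int_O\omega^N\ge\int_O(dd^cV)^N=\delta^N\int_O(dd^c\ell^2)^N.$$

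Let $O'$ be the component of $\{\ell<\epsilon R\}$ containing the trivial representation. For small $\epsilon$, Lemma 3 shows that $O'$ misses $\{|b|=1\}$, and then that $\Psi<\delta R^2$ on $O'$. So $O'\cap\{|q|\ge1\}\subset O$.

The map $x$ takes $O'$ onto the ball $\{\ell<\epsilon R\}$ of $\mathbf C^N$. For large $j$, the rotation invariant measure $(dd^c\ell^2)^N$ gives mass at least $cj^{N-1}$ to $\{j\le\ell\le j+1,\ |q|\ge1\}$. Summing over $j$ proves the lemma. ∎

## 5. Proof of the Proposition.

Distances and derivatives in $\mathcal M$ are measured in finitely many fixed local embeddings.

**Lemma 5.** *(i) Let $\rho$ be the monodromy of (8) in a unitary frame, with $|b|\le2$. For large $C$, the representations within $e^{-CR}$ of $\rho$ define points of $M_\lambda$ at distance $o(1)$ from that of $\rho$, uniformly.*

*(ii) At a point of $S_\lambda(a)$ where $|q_\nu|\ge e^{-aR}$, the map $(x_\nu,f_\nu)$ has a local inverse on a ball of radius $e^{-CR}$. Its first and second derivatives, as a map to $\mathcal M$, are at most $e^{C'R}$.*

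*(iii) Fix $a$. There is a plurisubharmonic function $\Phi$ on $M_\lambda$, with $|\Phi|\le CR$ on $\{|b|\le3\}$, such that for small $\lambda$*
$$\int_{S_\lambda(a)\cap W'}\varpi^N\le1+C\int_{M_\lambda\cap W}(dd^c\Phi)^N\wedge\varpi^N.\tag{11}$$
*Here $W'\Subset W$ are fixed open subsets of $\mathcal M$, and $\varpi$ is any semipositive $(1,1)$-form whose $C^1$ norm is bounded by a fixed power of $R$.*

**Proof.** (i) Take flat frames on a fixed finite good cover. They and their inverses have $C^j$ norms at most $C_jR^je^{CR}$, and their transition functions are fixed words in $\rho$. Replace these by the same words in a nearby $\rho'$. Patching over the cover identifies the two smooth bundles, by maps within $C_je^{CR}\|\rho'-\rho\|$ of the identity in $C^j$. So $\rho'$ is the monodromy of a connection whose difference from $\nabla$ tends to $0$ in $C^\infty$. Now use the compactness in (C) and the continuity of the classifying map to $\mathcal M$.

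(ii) On $\{q_\nu\ne0\}$, the variety ${\rm Hom}(\pi_1X,G)$ is smooth and $(x_\nu,f_\nu)$ is a submersion. By the Nullstellensatz, one of the relevant Jacobian minors is at least $e^{-CR}$ at $\rho$. The implicit function theorem gives a holomorphic section through $\rho$, with bounded variation, on an exponentially small ball. Shrink the ball so that (i) applies, and use Cauchy's estimates.

(iii) Let $\epsilon=e^{-C_1R}$, with $C_1$ large, and $\Phi=\sum_\nu\log(|f_\nu|^2+\epsilon^2)$. For $|w|\le\epsilon$, use (ii) to move $S_\lambda(a)\cap W'\cap\{|q_\nu|\ge e^{-aR}\}$ into $\{f_\nu=w\}\cap W$, keeping $x_\nu$ fixed. This map has bounded multiplicity, since $x_\nu$ is algebraic and étale there.

In the coordinates $x_\nu$, the density of $\varpi^N$ changes by at most $\epsilon e^{CR}$, and the total Euclidean volume is at most $e^{CR}$. So the integral changes by $o(1)$. Now average over $w$ against $(dd^c\log(|w|^2+\epsilon^2))^N$, which gives a fixed mass to $\{|w|\le\epsilon\}$. ∎

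**Lemma 6.** *There is $b_0\notin\Delta$, with $|b_0|\le1$, such that for every neighbourhood $U$ of $b_0$,*
$$\limsup_{\lambda\to0}R^{-N}\int_{S_\lambda\cap b^{-1}U}\omega^N>0 .$$

**Proof.** Near a point of $h^{-1}(\Delta)$ with $|b|\le1$, embed $\mathcal M$ in a ball $Q$, and take $Q'\Subset Q$. Let $s$ be a holomorphic function on $Q$, with $|s|<1$, extending an equation of $h^{-1}(\Delta)$. Put $V_j=\max(\log|s|,-j)$. The Chern–Levine–Nirenberg inequality [De, III.3], applied on $M_\lambda$, gives
$$\int_{M_\lambda\cap Q'}|V_j|\,(dd^c\Phi)^N\wedge\omega^N\le CR^N\int_{M_\lambda\cap Q}|V_j|\,d{\rm vol},$$
with $C$ independent of $j$ and $\lambda$.

As $\lambda\to0$, the currents $[M_\lambda]$ converge to the cycle $[M_0]$. By (B), $s$ vanishes identically on no component of $M_0$. After shrinking $Q$ slightly, the upper limit of the last integral is therefore bounded independently of $j$. So for small $\lambda$, the set $Q'\cap\{|s|<e^{-j}\}$ has mass at most $CR^N/j$.

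Take finitely many such balls and $j$ large. By (11), some neighbourhood in $\mathcal M$ of $h^{-1}(\Delta)\cap\{|b|\le1\}$ carries less than half of the lower bound in Lemma 4. The rest lies over a fixed compact subset of $B-\Delta$. ∎

We next describe $M_\lambda$ near $h^{-1}(b_0)$. In a chart, $b=u+\lambda e(u,y)+O(\lambda^2)$. The symplectic form of the twistor family is, to first order, that of $M_0$ plus a nonzero multiple of $\lambda\omega_I$, where $\omega_I$ is the Kähler form of $M_0$. So for a linear form $\ell$ on $B$, the form $\bar\partial_y\ell(e)$ is a fixed nonzero multiple of the contraction of $\omega_I$ with the Hamiltonian field of $\ell\circ h$.

These fields are all the translations of the torus, and $\omega_I$ restricts to a Kähler class on it. By Hodge theory on the fibres, there is a smooth $B$-valued function $e'$ near $h^{-1}(b_0)$ with $\bar\partial_y(e+e')=\kappa(u)d\bar y$, where $\kappa(u)$ is invertible. Thus $e+e'=\kappa(u)\bar y+f(u,y)$, with $f$ holomorphic in $y$. Extend $e'$ by (C), and set $\beta=R(b-b_0)+e'$.

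Around any value $u_0$, use the holomorphic coordinates $y$ and $v=R(u-u_0)+f(u_0,y)$ on $M_\lambda$. On bounded sets of $(v,y)$, with all derivatives,
$$\beta={\rm const}+v+\kappa(u_0)\bar y+O(\lambda).\tag{12}$$
Let $\beta_j$ be the real components of $\beta$, and $\mathsf g=\sum d\beta_j\wedge d^c\beta_j$. By (12), $\mathsf g$ is a Hermitian metric, constant up to $O(\lambda)$ in these coordinates, and $dd^c\beta_j=O(\lambda)\mathsf g$. Over a small enough ball $U$ around $b_0$, with $\bar U\cap\Delta=\emptyset$, we therefore have
$$\mathsf g\le\varpi:=dd^c|\beta|^2\le3\mathsf g,\qquad\int_{M_\lambda\cap b^{-1}U}\varpi^{2N}\le CR^{2N},\qquad dd^c\chi=O(R^{-2})\varpi.\tag{13}$$
Here $\chi$ is any fixed cut-off function of $\lambda\beta$. Let $S'$ be the part of $S_\lambda$ over a smaller concentric ball.

**Lemma 7.** *(i) The $\varpi$-volume of $S'$ is at most $CR^N$. For $p\in S'$, that of $S'\cap\{|\beta-\beta(p)|\le s\}$ is at most $C_s$.*

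*(ii) Fix a radius for the coordinates $(v,y)$. There is a $(1,1)$-form $\Xi$ on $S'$ such that $\int_{S'}\Xi\wedge\varpi^{N-1}\le CR^{N-1}$, and $\Xi\ge\frac12\mathcal G^*\omega_{FS}$ in each of these coordinate systems. Here $\mathcal G$ is the Gauss map of $S'$, with values in $\mathbf P(\Lambda^N\mathbf C^{2N})$.*

**Proof.** All points near $b^{-1}(\bar U)$ are good. By Lemma 5(i), the points of $S_\lambda$ over $U$ are represented at distance at least $e^{-CR}$ from the common zeros of the $q_\nu$ in $G^l$. By the Łojasiewicz inequality they lie in some $S_\lambda(a)$.

(i) Let $\phi$ be plurisubharmonic over $U$, with $|\phi|\le m$ and with derivatives bounded polynomially in $R$. Apply (11) to $dd^c\phi$, and integrate by parts $2N$ times with nested cut-offs. By (13),
$$\int_{S'}(dd^c\phi)^N\le1+C(R\cdot R^{-2})^N(mR^{-2})^NR^{2N}=1+C(m/R)^N.$$
Taking $\phi=|\beta|^2$ gives the first bound. For the second, take
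$$\phi=(1+|\beta-\beta(p)|^2)^{1/2}+C\lambda|\beta|^2 .$$
Then $m=O(R)$, and for large $C$ we have $dd^c\phi\ge(1+|\beta-\beta(p)|^2)^{-3/2}\mathsf g$.

(ii) Dividing the invariant volume form of $G^l$ by that of $G$ gives a nowhere vanishing algebraic volume form on the good part of $S$. Let $\mathsf n$ be the dual $N$-vector field. On $\{q_\nu\ne0\}$ it is an invertible regular function times the $N$-vector dual to $dx_\nu$. Lemma 5(ii) bounds its norm from above. Cauchy's estimate for $x_\nu$ bounds it from below. Thus $\log|\mathsf n|_{\mathsf g}=O(R)$.

For a constant metric, $dd^c\log|\mathsf n|^2=\mathcal G^*\omega_{FS}$. Passing to $\mathsf g$ adds to $\log|\mathsf n|^2$ a function of $(p,\mathcal G(p))$ of $C^2$ norm $O(\lambda)$. So for large $C$,
$$\Xi=dd^c\log|\mathsf n|_{\mathsf g}^2+C\lambda\varpi\ge\tfrac12\mathcal G^*\omega_{FS}.$$
Integrating by parts, and using (13) and (i) on a slightly larger ball, we get $\int\chi\,\Xi\wedge\varpi^{N-1}\le C(R\cdot R^{-2}+\lambda)R^N$. ∎

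We can now prove the Proposition. Work over a still smaller ball, along a sequence given by Lemma 6. By Lemma 7(i), and since $\omega\le C\varpi$, the points where $\omega^N\ge c\varpi^N$ on $TS'$ have volume at least $cR^N$, for small $c$. Since $du=O(\lambda)$ in the coordinates $(v,y)$, the tangent plane at such a point is a graph over $y$ with bounded slope. The bound does not depend on the size of the chart, since $dy$ and $dv=\partial\beta+O(\lambda)$ are independent of the chart up to $O(\lambda)$.

Fix a radius $s$, large compared with this slope and with the size of a fundamental domain. By Fubini's theorem and both parts of Lemma 7, one of these points $p$ satisfies
$$\varepsilon:=\int_{S'\cap B(p,4s)}|d\mathcal G|^2\le C/R .$$
Here balls are taken in the coordinates $(v,y)$.

We claim that $d\mathcal G\to0$ uniformly on $S'\cap B(p,2s)$. Let $p'$ maximize $d(p')|d\mathcal G(p')|$ on $S'\cap B(p,3s)$, where $d$ is the distance to the boundary of this ball. Put $t=c\min(d(p'),|d\mathcal G(p')|^{-1})$, with $c$ small. On $B(p',d(p')/2)$ we have $|d\mathcal G|\le2|d\mathcal G(p')|$. So the sheet through $p'$ is a graph of slope at most one over the ball of radius $t$ in its tangent plane.

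Apply the mean value inequality to the second derivatives of this graph. Then apply Lelong's monotonicity to the closed positive current $\mathcal G^*\omega_{FS}\wedge[S']$. We get
$$|d\mathcal G(p')|^2\le Ct^{-2N}\int_{S'\cap B(p',2t)}|d\mathcal G|^2\le Ct^{-2}\varepsilon .$$
Hence $d(p')|d\mathcal G(p')|\to0$, which proves the claim.

The sheet through $p$ is therefore a graph $v=v_\lambda(y)$ over the required ball, with $v_\lambda$ bounded. On it, $u=u_0+O(\lambda)$. Passing to a subsequence along which $u_0$ converges proves the Proposition. ∎

## 6. Connections on a fixed bundle.

Let $P$ satisfy condition (b) of Theorem 2. Its holomorphic connections form an affine space $\mathcal C$ of dimension $N$. The map $\mathcal C\to M_1$ is generically finite, since irreducible connections exist and ${\rm Aut}\,P$ is finite.

**Lemma 8.** *There is a hypersurface $\Delta\supset\Delta_0$ with the following property. For $b_*\notin\Delta$, in any chart covering $h^{-1}(b_*)$, there are an integer $m\geq1$ and a holomorphic function $y(u,t)$ near $(b_*,0)$ such that, for $t\ne0$, the graph $y=y(u,t)$ is an open piece of the image of $\mathcal C$ in $M_{t^m}$.*

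**Proof.** Let $\Lambda\subset M_1$ be the closure of the image of $\mathcal C$, and $\hat\Lambda$ its normalization in the function field of $\mathcal C$. Fix a nonzero vector $\sigma$ in the determinant line of $P$. For a section $s$ of $\mathcal L^k$, the ratio $s/\sigma^k$ is a polynomial on $\mathcal C$. We claim that it is regular on $\hat\Lambda$.

By normality, it is enough to bound it along punctured arcs of irreducible connections on $P$ which have a limit in $M_1$. After a ramified base change, such an arc is gauge equivalent to a holomorphic family $d+\mathcal A_t$ of flat connections defined on a whole disc. Define $\alpha_t,\theta_t$ as in Lemma 3. For $t\ne0$ the holomorphic bundle is constant, so $\dot\alpha_t=-\bar\partial_t\zeta_t$, where $\zeta_t$ is the infinitesimal gauge transformation. The Chern curvature is $-2\bar\partial_t\theta_t$.

By (D) and Stokes' formula, the radial derivative of $\log\|\sigma\|_Q$ is a constant times ${\rm Re}\int_X{\rm i\,tr}(\dot\alpha_t\wedge\theta_t)$. This is bounded, so $\|\sigma\|_Q$ stays away from $0$. As $\|s\|_Q$ is bounded, the claim follows. By (A), $\hat\Lambda$ thus carries $N$ algebraically independent regular functions.

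Let $\mathcal Y$ be the normalization of the closure of $\mathbf C^\times\Lambda$ in $\mathcal M$, in the function field of $\mathcal C\times\mathbf C^\times$. Its fibre $\mathcal Y_0$ over $\lambda=0$ is nonempty by (A), and its complement is $\hat\Lambda\times\mathbf C^\times$. Let $\mathcal O_j$ be the space of regular functions of weight $j$ on $\mathcal Y$. Every regular function on $\hat\Lambda$, multiplied by a power of $\lambda$, extends to $\mathcal Y$. So $\dim\mathcal O_j\ge cj^N$.

On the other hand, $\mathcal O_j/\lambda\mathcal O_{j-1}$ embeds in the weight $j$ part of $H^0(\mathcal Y_0,\mathcal O)$. Since $h$ is proper, this is a finite graded $\mathbf C[B]$-module supported on $h(\mathcal Y_0)$. No nonzero function is divisible by all powers of $\lambda$. Hence $\dim\mathcal O_j=O(j^{\dim h(\mathcal Y_0)})$. It follows that some component of $\mathcal Y_0$ dominates $B$.

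At a general point of this component, $\mathcal Y$ is smooth, $\lambda=t^m$ for a local equation $t$ of the component, and $h$ is étale on the component. So $(u,t)$ are local coordinates on $\mathcal Y$. Such points exist over the complement of a hypersurface of $B$.

Finally, let $\Lambda'\subset\Lambda$ be a proper closed subset outside which $\mathcal C\to\Lambda$ is étale and onto. The closure of $\mathbf C^\times\Lambda'$ meets $M_0$ in dimension less than $N$. We include the image of this intersection in $\Delta$. ∎

**End of the proof of Theorem 2.** Apply the Proposition to the hypersurface of Lemma 8, and put $t=\lambda^{1/m}$. By Cauchy's estimates, $u_\lambda\to b_*$ in $C^1$ on compact sets. So for small $\lambda$, the map $u\mapsto u_\lambda(y(u,t))$ is a contraction of a small ball around $b_*$. Its fixed point is a transverse intersection of the two graphs. This point is the class of a good $g\in G^l$ with $P_g\cong P$.

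Inside $T_gM_B=H^1(\pi_1X,\mathfrak g)$, the two graphs have tangent spaces $H^1(\Gamma,\mathfrak g)$ and $H^0(X,\Omega^1\otimes\mathfrak g_P)$. The second injects because $H^0(X,\mathfrak g_P)=0$. A holomorphic twisted form with zero periods has a primitive on $\Omega$, so its class lies in both. By transversality it is zero. Lemma 1 gives $Z(g)\ne0$. ∎

*Remarks.*

1. Stability cannot be weakened to semistability. Let $G=SL_2$. Let $\eta$ be the line bundle of a character $\pi_1X\to\{\pm1\}$ which is nontrivial on $\Gamma_1$, and let $P=\eta\oplus\eta$. Then $P\cong P_g$ for some diagonal $g$, but $Z(g)=0$ for *every* $g$ with $P_g\cong P$. Indeed, if $Z(g)\ne0$, the sections of the trivial bundle $\mathfrak g_P$ are constant by Lemma 1, so $g_i=\pm1$. Then $\eta$ comes from a unitary character trivial on $\Gamma_1$. This is impossible, since a line bundle determines its unitary character.

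2. Changing the uniformization does not help in general. For $G=SL_2\times SL_2$, use two characters with nonzero cup product in $H^2(X,\mathbf Z/2)$. They cannot both factor through the same free quotient of $\pi_1X$. So the resulting semistable bundle is a regular point of the $r$-matrix for no Schottky uniformization of $X$.

3. We have not classified the bundles $P_g$ with $g$ reducible and $Z(g)\ne0$. By Lemma 1 they include those given by reducible unitary $g$.
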